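\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X_\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ls}{\lesssim}
\newcommand{\ju}{\langle u\rangle}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}

\title{Finite time blow-up and global isotropic solutions\\ for the Balescu-Lenard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spatially homogeneous Balescu-Lenard equation in three dimensions with large initial data. For the Coulomb potential with the usual cutoff at large wave numbers, and for soft repulsive potentials, we prove that smooth solutions can blow up in finite time. The collisions drive a Penrose stable plasma to the threshold of instability, and the fourth derivatives of the solution become unbounded. In the Coulomb case the screening length diverges like $(T^*-t)^{-1/2}$. The initial data can be arbitrarily close to a Maxwellian in $H^s$, $s<3/2$. In contrast, we show that for the Coulomb potential isotropic data of any size, with exponential tails, generate global smooth solutions.
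\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Balescu-Lenard equation far from equilibrium}

The slow relaxation of a homogeneous system with long-range interactions is described by the kinetic equation of Balescu \cite{Bal} and Lenard \cite{Len}:
\begin{equation}\label{BL}
\partial_tf=Q(f):=\nabla_v\cdot\iint k\otimes k\,\frac{|\hat\phi(k)|^2\,\delta(k\cdot(v-v'))}{|\eps(k,k\cdot v)|^2}\,(\nabla_v-\nabla_{v'})\big(f(v)f(v')\big)\,dk\,dv'.
\end{equation}
Here $\phi$ is the interaction potential and $\eps$ is the dielectric function, which depends on $f(t)$. The equation rests on Bogolyubov's hypothesis that the two-particle correlations follow, at each instant, the steady state associated with $f(t)$. Vel\'azquez and Winter \cite{VW} constructed these steady states and estimated their range. They assume that $f$ is stable in the sense of Penrose \cite{Pen}. Without this assumption $\eps$ has zeros, and the integral in \eqref{BL} is in general divergent.

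The theory is therefore self-consistent only as long as the collisions keep the plasma stable. Whether they always do so is the central question for the Cauchy problem with large data. For the Landau equation, which is \eqref{BL} with $\eps\equiv1$, Guillen and Silvestre \cite{GS} proved that smooth solutions never blow up. We show that the corresponding statement for \eqref{BL} is false. We also show that it is true for isotropic Coulomb plasmas with exponential tails.

We recall what is known. Strain \cite{Str} analyzed the linearized equation for the Coulomb potential. For smooth potentials, Duerinckx and Winter \cite{DW} proved global well-posedness near a Maxwellian and local well-posedness for large stable data. They singled out the possible degeneracy of $\eps$ as an obstacle to a global theory, and left the Coulomb case open even locally in time. Jung and Nguyen \cite{JN} extended the perturbative result to a periodic box, and a numerical method is developed in \cite{CGMT}. Steps towards a derivation of \eqref{BL} from particle systems can be found in \cite{DSR,DLB}.

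The idea that collisional relaxation may end in a collective instability is known in the physics of attractive systems. It has been observed numerically for the Hamiltonian mean field model \cite{CCGM} and for stellar discs \cite{DFP}. We are not aware of a proof for \eqref{BL}. Our potentials are repulsive, so every Maxwellian is stable and the loss of stability is not forced by the $H$-theorem.

\subsection{Loss of screening through collisions}

Consider a Maxwellian from which a small fraction of the particles with $v_3\approx0$ has been removed. If this groove is deep enough, there is a weak two-stream instability in the direction $e_3$. It can be suppressed by adding a very small population of cold particles at rest, since such particles screen efficiently. The collisions heat the cold particles much faster than they fill the groove, and so they bring the instability back.

There is one serious objection to this picture. As $\eps$ degenerates, the collisions become stronger, and they might halt the approach to the threshold. To exclude this we need estimates that do not depend on the distance to the threshold. The coefficients of \eqref{BL} are averages over all planes through $v$, and $\eps$ degenerates at a single plane. Using the invariance under rotations, we show that the resulting singularity is concentrated at $v=0$. At this point an even solution satisfies $\nabla f=0$, which suffices to close weighted Schauder estimates.

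The mechanism behind the global result is different. For the Coulomb potential, dynamical screening bounds the friction force by a constant that is independent of $f$. This has no analogue for the Landau equation, and it takes the place of the monotonicity of the Fisher information used in \cite{GS}.

\subsection{On the scope of the results}

We work with distributions that decay exponentially in $v$. As observed in \cite{Str,VW}, the Coulomb kernel is sensitive to the tail of $f$, so some class of tails has to be fixed. We do not treat Gaussian tails, the long time behavior of the isotropic solutions, or weak continuations beyond the blow-up time.

\section{Preliminary and main results}

\subsection{Definitions and assumptions}

\begin{notation}
We write $\rho=\langle v\rangle=(1+|v|^2)^{1/2}$ and $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. For $(\om,u)\in S^2\times\R$ we set
\[
Rk(\om,u)=\int_{\om\cdot v=u}k,\qquad R^*G(v)=\int_{S^2}G(\om,\om\cdot v)\,d\om,\qquad P^+G(\om,u)=\int_\R\frac{G(\om,\tilde u)}{\tilde u-u-i0}\,d\tilde u .
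\]
A prime on a function of $(\om,u)$ denotes $\partial_u$. The generators of rotations, acting on $v$ or on $\om$, are $\Omega_1,\Omega_2,\Omega_3$. The letter $\Gamma$ stands for any of the fields $u\partial_u,\Omega_i$.
\end{notation}

The operator $P^+$ is bounded on $L^2(du)$ and on $L^4(u^2du)$, is of weak type $(1,1)$, and maps $C^\beta\cap L^1$ to $C^\beta$ for $0<\beta<1$ (cf. \cite{Ste}).

\begin{assumption}[Potentials]\label{pot}
We consider two classes of potentials, with $r=|k|$.
\begin{itemize}
\item The Coulomb potential: $\hat\phi(r)=r^{-2}\mathbf 1_{r\le k_0}$ with an arbitrary cutoff $k_0>0$. We set $s_0=0$ and $s_1=k_0^2$.
\item Soft potentials: $\phi\ne0$ is a radial Schwartz function with $\phi\ge0$ and $\hat\phi\ge0$. We set $s_0=s_1=1/\hat\phi(0)$.
\end{itemize}
\end{assumption}

In both cases the function $s(r)=1/\hat\phi(r)\in(0,\infty]$ satisfies
\begin{equation}\label{sr}
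s(r)\ge s_0+cr^2\quad\text{for all }r,\qquad s(r)\le s_0+Cr^2\quad\text{for small }r.
\end{equation}

\begin{definition}[Dielectric function and stability]
Let $F=Rf$ and $\alpha=\alpha[f]=P^+F'$, so that $\Im\alpha=\pi F'$. The dielectric function is $\eps(r\om,ru)=1-\hat\phi(r)\alpha(\om,u)$. We call $f$ stable if it satisfies the Penrose condition
\[
\alpha(\om,u)\notin[s_0,\infty)\qquad\text{for all }(\om,u)\in S^2\times\R .
\]
\end{definition}

The function
\[
w(z)=\int_0^\infty\frac{r^3\,dr}{|s(r)-z|^2}
\]
is smooth and positive on $\mathbb C\setminus[s_0,\infty)$. Using polar coordinates $k=r\om$, equation \eqref{BL} becomes
\begin{equation}\label{eq}
\begin{gathered}
\partial_tf=\nabla\cdot(a\nabla f-bf),\qquad a=R^*(\om\otimes\om\,W),\qquad b=R^*(\om Z),\\
W=w(\alpha)F,\qquad Z=w(\alpha)F' .
\end{gathered}
\end{equation}

\begin{definition}[Solutions]
For $\kappa>0$, let $\X$ be the set of positive functions
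\[
f=e^{-\rho}(\kappa+g),\qquad g\in H^\infty=\textstyle\bigcap_nH^n(\R^3).
\]
A solution on $[0,T)$ is a family of stable functions $f(t)\in\X$ that satisfies \eqref{eq}, with $g\in C^1([0,T);H^n)$ for every $n$.
\end{definition}

Throughout, $g,F,\alpha,W,\dots$ are the functions associated with $f$, and likewise for $f_0$, $f_*$, etc.

\subsection{Results of the paper}

The first result provides the solutions that we study.

\begin{theorem}[Local solutions]\label{T1}
Let $\phi$ satisfy Assumption \ref{pot}. For every stable $f_0\in\X$ there is a unique maximal solution with $f(0)=f_0$. It is defined on an interval $[0,T^*)$ with $T^*\in(0,\infty]$.
\end{theorem}

By uniqueness, even and radial data give even and radial solutions. For even $f$ the number $\alpha(\om,0)$ is real, and we define the stability margin
\[
\eta=s_0-\max_{\om\in S^2}\alpha(\om,0).
\]
The following theorem is our main result.

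\begin{theorem}[Blow-up]\label{T2}
Let $\phi$ satisfy Assumption \ref{pot}, and let $0\le s<3/2$, $j\ge0$ and $\nu>0$. There exist $\kappa>0$ and an even, stable probability density $f_0\in\X$ with $\|\rho^j(f_0-M)\|_{H^s}\le\nu$ for which $T^*<\infty$. The solution satisfies
\begin{gather}
c\,(T^*-t)\le\eta(t)\le C\,(T^*-t),\label{rate}\\
\sup_{t<T^*}\|f(t)\|_{C^2}<\infty,\qquad\int_0^{T^*}\|\rho^3\nabla^4f(t)\|_{L^\infty}\,dt=\infty .\label{blow}
\end{gather}
The same blow-up occurs for all even data $e^{-\rho}(\kappa+g)\in\X$ with $g$ sufficiently close to $g_0$ in $H^6$.
\end{theorem}

In the Coulomb case $\eps(r\om,0)=1+(rL(\om))^{-2}$, where $L(\om)=|\alpha(\om,0)|^{-1/2}$ is the screening length in the direction $\om$. For a Maxwellian it is the Debye length. By \eqref{rate}, $\max_\om L(\om)$ diverges like $(T^*-t)^{-1/2}$, although density and temperature stay constant.

\begin{theorem}[Global isotropic solutions]\label{T3}
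Let $\phi$ be the Coulomb potential. Every radial probability density $f_0\in\X$ is stable, and its solution has $T^*=\infty$.
\end{theorem}

These theorems are proved in Subsection \ref{S:loc}, Section \ref{S:blow} and Section \ref{S:rad}, respectively.

\subsection{Auxiliary results}

As in \cite{DW}, we rely on the smoothing property of the Radon transform. We need a weighted version. For $n\ge2$ let
\[
\tn{G}_n=\sum_{|\gamma|\le2,\ j+|\gamma|\le n}\|\ju\,\Gamma^\gamma\partial_u^jG\|_{L^2(S^2\times\R)} .
\]

\begin{lemma}\label{radon}
We have $\|\partial_uRk\|_2^2=8\pi^2\|k\|_2^2$ and
\begin{gather}
\|\rho^{-1}R^*G\|_2+\|\nabla R^*G\|_2\ls\|G\|_2,\label{R1}\\
\sum_{j=0}^3\|\rho^{j-1}\nabla^jR^*G\|_{L^2(|v|>1)}\ls\sum_{|\gamma|\le2}\|\Gamma^\gamma G\|_2,\label{R2}\\
\sum_{j=0}^{n+1}\|\rho^{\min(j-1,2)}\nabla^jR^*H\|_2\ls\tn G_n\qquad\text{for }H\in\{G,uG\}.\label{R3}
\end{gather}
\end{lemma}
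\begin{proof}
The Fourier transform of $Rk(\om,\cdot)$ is the restriction of $\hat k$ to $\R\om$, so the identity is Plancherel's theorem. We have
\begin{equation}\label{comm}
\nabla R^*=R^*\om\partial_u,\qquad v\cdot\nabla R^*=R^*u\partial_u,\qquad\Omega R^*=R^*\Omega,\qquad|v|^2\nabla=v(v\cdot\nabla)-v\times\Omega .
\end{equation}
Duality and Hardy's inequality give \eqref{R1}. By \eqref{comm}, each operator $|v|\nabla$ costs one field $\Gamma$, and each further derivative costs one $\partial_u$. This yields \eqref{R2} and \eqref{R3}.
\end{proof}

Next we describe the tails. Since $F(-\om,-u)=F(\om,u)$, it suffices to consider $u>1$. There we regard functions of $(\om,u)$ as functions of $p=u\om\in\R^3$. Such a function is called a symbol if its derivatives of order $j$ are $O(|p|^{-j})$ for all $j\ge0$. Put
\[
y=(y_1,y_2,y_3)=\big(u^2\Re\alpha,\ -e^uF'/u,\ e^uF/u\big).
\]

\begin{lemma}\label{tail}
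Let $f\in\X$. Then $y=\bar y+\tilde y$, where $\bar y$ is a symbol that depends only on $\kappa$ and on the mass and momentum of $f$, and whose components have positive limits at infinity. For all $n,N\ge0$ the affine maps
\[
g\mapsto\tilde y\in|p|^NH^n(|p|>1),\qquad g\mapsto(\alpha,F)\in H^n(S^2\times\R)
\]
are continuous on $\rho^NH^n(\R^3)$.
\end{lemma}
\begin{proof}
The contribution of $\kappa e^{-\rho}$ to $(y_2,y_3)$ is the symbol $2\pi\kappa e^{u-\ju}(1,(1+\ju)/u)$. Let $k=e^{-\rho}g$. The values of $Rk$ for $u>U$ depend only on the values of $k$ for $|v|>U$. Hence Lemma \ref{radon} gives, for $i+l\le n$ and $U\ge1$,
\[
e^UU^{-l-N}\|\partial_u^{i+1}\Omega^lRk\|_{L^2(S^2\times[U,U+1])}\ls\sum_{j\le n}\|e^{-(\rho-U)/2}\rho^{-N}\nabla^jg\|_{L^2(|v|>U)} .
\]
We sum the squares over integers $U$ and use $dp=u^2d\om\,du$. This proves the claim for $y_2$. Integrating in $u$ from infinity proves it for $y_3$. In the same way $\ju^3F$ and $\ju^3F'$ lie in $H^n(S^2\times\R)$. Finally, with $m=\int f$ and $\mathbf m=\int vf$,
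\begin{equation}\label{mom}
u\alpha=P^+[uF'],\qquad u^3\alpha=mu+2\om\cdot\mathbf m+P^+[u^3F'] .
\end{equation}
This gives the claim for $y_1$.
\end{proof}

\begin{definition}\label{unif}
A subset of $\X$ is uniformly stable if there are $C_0$ and $U\ge3$ such that its elements satisfy
\begin{enumerate}
\item[(i)] $C_0^{-1}\le\kappa+g\le C_0$;
\item[(ii)] $|\alpha|\le C_0$ and $\dist(\alpha,[s_0,\infty))\ge C_0^{-1}$ for $|u|\le U+1$;
\item[(iii)] $|\alpha|\le s_1/2$ and $y_1,y_2\in[C_0^{-1},C_0]$ for $u\ge U$.
\end{enumerate}
\end{definition}

By Lemma \ref{tail} and the embedding $H^2\subset C_0$, conditions (i) and (iii) hold when $g$ ranges over a small $H^2$ ball around any element of $\X$. If this element is stable, so does (ii).

We fix an even smooth function $\chi$ with $\chi=1$ on $[-1,1]$ and support in $[-2,2]$.

\begin{lemma}\label{WZ}
On a uniformly stable set we have $|W|+|Z|\ls\ju^{-2}$, $c\rho^{-3}\le a\le C$, and
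\begin{equation}\label{tame}
\tn{(W,Z)}_n\le C_n(1+\|g\|_{H^n}),\qquad\|\ju(W_1-W_2,Z_1-Z_2)\|_2\ls\|g_1-g_2\|_2 .
\end{equation}
Suppose that (ii) is only required for $|u|\ge u_0>0$. Then \eqref{tame} holds for $V=(1-\chi(u/u_0))(W,Z)$. Moreover, the map $g\mapsto V$ is continuous from $H^2\cap\rho^NH^3$ to the norm $\tn V_2+\|\ju^{-N}\partial_u^3V\|_2$.
\end{lemma}
\begin{proof}
Where (ii) holds, $W$ and $Z$ are smooth functions of $(\alpha,F)$, which ranges over a compact set. There the claims follow from Lemma \ref{tail} and Moser's composition estimate.

For $u\ge U$ we write $u^2(W,Z)=\Phi(u,y)$. For soft potentials, $\Phi$ and its derivatives are exponentially small. For the Coulomb potential and $z=x+ix'$ with $0<x\le s_1/2$, an integration gives
\[
w(z)=\frac{\pi x}{2|x'|}+\frac12\log\frac{|s_1-z|}{|z|}-\frac x{2x'}\Big(\arctan\frac{x'}{s_1-x}+\arctan\frac{x'}x\Big).
\]
The last two terms are smooth across $x'=0$, with derivatives bounded by powers of $1/x$. Since $x=y_1/u^2$ and $x'=\pi F'$, we obtain
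\[
\Phi(u,y)=\Big(\frac{y_1y_3}{2y_2},-\frac{y_1}2\Big)
\]
up to a function that is exponentially small with all its derivatives.

In both cases we cut off $\Phi$ outside the range allowed by (i) and (iii). By Moser's estimate, $\Phi(u,y)$ is the sum of the symbol $\Phi(u,\bar y)$ and a function with $H^n(dp)$ norm at most $C_n(1+\|g\|_{H^n})$. As $\Gamma=O(|p|)\nabla_p$, this gives the first estimate in \eqref{tame}. The second holds because $\Phi$ is Lipschitz in $y$. The continuity statement follows from the chain rule and $H^1\subset L^3\cap L^6$, because each term of a third derivative contains at most one factor of order greater than one.

Finally $W\ge0$ everywhere and $W\ge c$ for $|u|\le1$. Therefore $a\ge c\int_{|\om\cdot v|\le1}\om\otimes\om\,d\om\ge c\rho^{-3}$.
\end{proof}

We also use the interior Schauder estimate for coefficients that are only measurable in time \cite{Bra,Lie,KP}.

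\begin{lemma}\label{schauder}
Let $\beta\in(0,1)$, $\Lambda\ge2$, and let $k$ be a smooth solution of
\[
\partial_tk-a:\nabla^2k-e\cdot\nabla k-e_0k=S\qquad\text{on }[0,T]\times B_2 .
\]
Suppose that $a\ge\Lambda^{-1}$ and $\sup_t\|(a,e,e_0)\|_{C^\beta}\le\Lambda$. Then, with $C$ depending only on $\beta$,
\[
\sup_t\|k\|_{C^{2,\beta}(B_1)}\le\Lambda^C\Big(\|k(0)\|_{C^{2,\beta}(B_2)}+\sup_t\|S\|_{C^\beta(B_2)}+\sup|k|\Big).
\]
\end{lemma}

The polynomial dependence on $\Lambda$ comes out of the usual proof. For $a=a(t)$ the fundamental solution is a Gaussian with covariance between $2(t-t')/\Lambda$ and $2\Lambda(t-t')$. In the general case one freezes the coefficients on balls of radius $\Lambda^{-C}$.

\subsection{Local solutions}\label{S:loc}

In terms of $g$, equation \eqref{eq} reads
\begin{equation}\label{geq}
\partial_tg=\nabla\cdot(a\nabla g)+\fc\cdot\nabla g+\fd(\kappa+g),\qquad\fc=-2a\nabla\rho-b,\quad\fd=(\nabla\rho-\nabla)\cdot(a\nabla\rho+b).
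\end{equation}
Observe that
\begin{equation}\label{av}
a\nabla\rho=\rho^{-1}av=\rho^{-1}R^*(\om uW),\qquad b\cdot\nabla\rho=\rho^{-1}R^*(uZ).
\end{equation}
Let $\Pi=(\rho^{3/2}\nabla a,\nabla\fc,\fd)$. From \eqref{R3} and Sobolev's inequality on dyadic annuli we get
\begin{equation}\label{Pi}
\|(a,\fc,\Pi)\|_\infty+\|\nabla\Pi\|_6\ls\tn{(W,Z)}_2,\qquad\|\fd\|_{H^n}+\sum_{j=2}^n\|\nabla^j\Pi\|_2\ls\tn{(W,Z)}_n .
\end{equation}

Let $\psi(v)$ be a cutoff function. We apply $\partial^\gamma$ to \eqref{geq}, test with $\psi^2\partial^\gamma g$, and use $a\ge c\rho^{-3}$. This gives
\begin{equation}\label{en}
\frac d{dt}\|\psi\partial^\gamma g\|^2\ls\|\partial^\gamma g\|^2+\|\rho^{3/2}[\partial^\gamma,a]\nabla g\|^2+\|[\partial^\gamma,\fc]\nabla g\|^2+\|\partial^\gamma(\fd(\kappa+g))\|^2 .
\end{equation}
The norms are those of $L^2(\operatorname{supp}\psi)$. The constant depends on $c$ and on the suprema of $a,\fc,\nabla\fc,\psi,\nabla\psi$ on this set.

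Now take $\psi=1$ and $|\gamma|\in\{0,n\}$, where $n\ge2$. Apart from $\kappa\partial^\gamma\fd$, the last three terms are bounded by products $|\nabla^l\Pi||\nabla^ig|$ with $l+i\le n$, and with $l+i\ge2$ if $l\ge1$. Moser's product estimate and \eqref{Pi} yield
\begin{equation}\label{en2}
\frac d{dt}\|g\|_{H^n}^2\le C_n\Big(\|g\|^2_{H^n}+(1+\|g\|_\infty)^2\,\tn{(W,Z)}_n^2\Big),
\end{equation}
where $C_n$ depends on $c$ and $\|(a,\fc,\Pi)\|_\infty$. This is a linear estimate: $W$ and $Z$ need not be those of $g$.

\begin{proof}[Proof of Theorem \ref{T1}]
Fix a closed, uniformly stable $H^2$ ball around $g_0$, and let $T\le1$. Let $\mathcal K$ be the set of paths $\tilde g\in C([0,T];H^\infty)$ in this ball such that
\[
\tilde g(0)=g_0,\qquad\|\tilde g(t)\|_{H^n}^2\le2(1+\|g_0\|_{H^n}^2)e^{\lambda_nt}\quad\text{for all }n\ge3 .
\]
Given $\tilde g\in\mathcal K$, let $g$ solve the linear equation \eqref{geq} with the coefficients of $\tilde g$ and with $g(0)=g_0$. It exists by \eqref{en2} and vanishing viscosity.

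Estimate \eqref{en2} with $n=2$ bounds $g$ in $H^2\subset L^\infty$. Then \eqref{en2} and \eqref{tame} show that the bounds for $n\ge3$ are reproduced if the $\lambda_n$ are large, independently of $T$. Since $\partial_tg$ is bounded in $H^1$ and $g$ in $H^3$, we have $\|g-g_0\|_{H^2}\ls\sqrt T$. So $g\in\mathcal K$ for small $T$.

For two paths, \eqref{R1}, \eqref{av} and \eqref{tame} bound the differences of the coefficients by
\[
\|\nabla(a_1-a_2)\|_2+\|\fc_1-\fc_2\|_6+\|\fd_1-\fd_2\|_2\ls\|\tilde g_1-\tilde g_2\|_2 .
\]
Thus $g_1-g_2$ solves a linear equation with a source of size $C\|\tilde g_1-\tilde g_2\|_2$ in $L^2$. For small $T$, the map $\tilde g\mapsto g$ is a contraction on $\mathcal K$ for the metric of $C([0,T];L^2)$, for which $\mathcal K$ is complete. The same estimate gives uniqueness.
\end{proof}

\begin{lemma}[Continuation]\label{cont}
Let $T<\infty$. If a solution is uniformly stable on $[0,T)$ and $\sup_{t<T}\|\Pi\|_\infty<\infty$, then $T^*>T$. The bound on $\Pi$ is automatic if $g$ is bounded in $H^2$.
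\end{lemma}
\begin{proof}
By \eqref{en2} and \eqref{tame}, all Sobolev norms of $g$ and $\partial_tg$ are bounded. Hence $f(t)$ has a stable limit in $\X$ as $t\to T$, and Theorem \ref{T1} applies to it. The last claim follows from \eqref{Pi}.
\end{proof}

\section{Loss of stability in finite time}\label{S:blow}

In this section all distributions are even. Then $\alpha(\om,-u)=\overline{\alpha(\om,u)}$, $F'(\om,0)=0$ and $\nabla f(0)=0$.

\begin{definition}
An even function $f_*\in\X$ is a threshold state if
\begin{itemize}
\item $\alpha_*(\pm e_3,0)=s_0$, and $\alpha_*\notin[s_0,\infty)$ at all other points;
\item $F_*''(e_3,0)>0$, and the Hessian of $\alpha_*(\cdot,0)$ at $e_3$ is negative definite.
\end{itemize}
\end{definition}

\subsection{The coefficients near a threshold state}

\begin{notation}
We fix $\beta=1/10$ and $\Sigma=S^2\times[-2,2]$. For functions on $\Sigma$ and on $\R^3$ we use the scaled H\"older norms
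\[
|G|_*=\sup_{\om}\sup_{0<\tau\le1}\|G(\om,\tau\,\cdot)\|_{C^\beta(1\le|u|\le2)},\qquad\|k\|_v=\sup_{B_v}|k|+r_v^\beta[k]_{C^\beta(B_v)},
\]
where $r_v=\min(|v|,1)$ and $B_v=B(v,r_v/2)$. With a direction $\om_0$ we associate
\[
\theta=\dist(\om,\{\pm\om_0\}),\qquad\zeta=\theta^2+|u| .
\]
We write $G=O_*(\zeta^{-j})$ if $G$ is a sum of a bounded number of functions with $|\zeta^jG_i|_*\le C$. Each of them may have its own direction $\om_0$.
\end{notation}

\begin{lemma}\label{geom}
Let $f_*$ be a threshold state. There is $\delta_1>0$ with the following property. Let $f\in\X$ be even, with $\eta\ge0$ and
\[
\|\alpha-\alpha_*\|_{C^1(\Sigma)}+\|(\alpha-\alpha_*)(\cdot,0)\|_{C^2(S^2)}\le\delta_1,\qquad\sum_{j\le2}|\nabla_{\om,u}^j(\alpha,F)|_*\le\Lambda .
\]
Then $\alpha(\cdot,0)$ is maximal exactly at two points $\pm\om_0$ near $\pm e_3$. On $\Sigma$ we have, with constants depending only on $f_*$ and $\Lambda$,
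\begin{gather}
\dist(\alpha,[s_0,\infty))\simeq|\alpha-s_0|\simeq\eta+\zeta,\label{dist}\\
\begin{gathered}
W,\ Z,\ Z',\ (uW)'=O_*(\zeta^{-1/4}),\qquad\Gamma^\gamma Z=O_*(\zeta^{-1/2}),\\
W',\ \Gamma^\gamma W,\ Z'',\ (uW)''=O_*(\zeta^{-1})\qquad\text{for }|\gamma|\le2 .
\end{gathered}\label{sing}
\end{gather}
\end{lemma}
\begin{proof}
Outside a fixed small neighborhood of $(\pm e_3,0)$, the function $\alpha$ stays away from $[s_0,\infty)$ and the claims are clear. Inside it, the two nondegeneracy conditions give
\[
s_0-\alpha(\om,0)\simeq\eta+\theta^2,\qquad|\Im\alpha|\ge c|u|,\qquad|\alpha(\om,u)-\alpha(\om,0)|\le C|u| .
\]
This implies \eqref{dist}. By \eqref{dist} and \eqref{sr} we have $|s(r)-\alpha|\gtrsim r^2+\eta+\zeta$. Hence
\begin{equation}\label{wj}
w(\alpha)\ls1+|\log(\eta+\zeta)|,\qquad|\nabla^jw(\alpha)|\ls(\eta+\zeta)^{-j}\quad\text{for }j\ge1 .
\end{equation}
Since $\alpha$ is Lipschitz and $|u|\le\zeta$, it follows that $w(\alpha)=O_*(\zeta^{-1/4})$ and $\nabla^jw(\alpha)=O_*(\zeta^{-j})$. Furthermore $\Gamma\alpha=O_*(\zeta^{1/2})$, because $\om_0$ is a critical point of $\alpha(\cdot,0)$. Finally $F'$ and $uF$ are $O_*(\zeta)$. Now \eqref{sing} follows from the chain rule.
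\end{proof}

Thus two rotations cost no more than one derivative in $u$. The next lemma turns this into estimates for $a$ and $b$.

\begin{lemma}\label{coef}
Let $(W,Z)=(W^s,Z^s)+(W^r,Z^r)$. Suppose that the first pair is supported in $\Sigma$ and satisfies \eqref{sing}, and that
\begin{equation}\label{reg}
\tn{(W^r,Z^r)}_2+\|\ju^{-N}\partial_u^3(W^r,Z^r)\|_2\le C .
\end{equation}
Then $a$ is bounded in $C^\beta$, $b$ in $C^{1,\beta}$, and $\nabla(av)$ in $L^\infty$. Moreover,
\begin{equation}\label{ab}
\|\nabla a\|_v\ls r_v^{-1/4},\qquad r_v^2\|\nabla^2a\|_v+\|\nabla^2b\|_v+\|\nabla^2(av)\|_v\ls r_v^{-1/4}\rho^{N+1}.
\end{equation}
On $\{|v|>1\}$, the functions $\fc,\Pi$ are bounded in $L^\infty$, $\nabla\Pi$ in $L^6+L^\infty$, and $\fd$ in $H^2$.
\end{lemma}
\begin{proof}
The claims are linear in $(W,Z)$, so we treat the two pairs separately.

For the regular pair, \eqref{R3} and \eqref{Pi} give everything except the bounds on second derivatives in \eqref{ab}. On $B(v,1)$, the function $R^*G$ depends only on the values of $G$ for $|u|\le|v|+1$. So \eqref{R1} and \eqref{reg} bound these second derivatives by $C\rho^{N+1}$ in $H^2(B(v,1))\subset C^\beta$.

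For the singular pair we claim that
\begin{equation}\label{key}
\int_{S^2}\frac{|\om\cdot v|^{-\beta}}{\theta^2+|\om\cdot v|}\,d\om\le C_q|v|^{-q}\qquad\text{for }2\beta<q<1 .
\end{equation}
Indeed, the integrand is at most $\theta^{-2+2(q-\beta)}|\om\cdot v|^{-q}$. The integral of $|\om\cdot v|^{-q}$ over a cap of radius $\tau$ is at most $C\tau^{2-q}|v|^{-q}$. So the region $\theta\simeq\tau$ contributes $C\tau^{q-2\beta}|v|^{-q}$, which is summable over dyadic $\tau\le2$.

If $G$ is supported in $\Sigma$ and $|\zeta G|_*\le1$, then
\[
|G(\om,u_1)-G(\om,u_2)|\ls|u_1-u_2|^\beta\sum_{i=1,2}\frac{|u_i|^{-\beta}}{\theta^2+|u_i|}.
\]
Therefore \eqref{key} gives $\|R^*G\|_v\ls|v|^{-q}$ whenever $G=O_*(\zeta^{-1})$. Also $R^*G$ is bounded whenever $G=O_*(\zeta^{-1/4})$. By \eqref{comm}, \eqref{av} and \eqref{sing}, the contribution of the singular pair satisfies
\[
\rho\|\nabla a\|_v+|v|^2\|\nabla^2a\|_v+\|\nabla^2b\|_v+\|\nabla^2(av)\|_v\ls|v|^{-q},
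\]
and $a,b,\nabla b,\nabla(av)$ are bounded. The choice $q=1/4$ gives \eqref{ab} and the global H\"older bounds. The choice $q=1/2$ bounds $\rho^{3/2}\nabla a$ and its gradient for $|v|>1$. Finally, $\Gamma^\gamma(uW^s)$ and $\Gamma^\gamma Z^s$ are bounded in $L^2$. The claims for $\fc$ and $\fd$ then follow from \eqref{av} and \eqref{R2}.
\end{proof}

The lemma also applies when $\eta=0$. In that case the functions in \eqref{sing} are integrable and smooth outside two points, so they agree with the distributional derivatives.

\begin{lemma}\label{plane}
If $\|k\|_v\le r_v^{-5/4}\rho^{-5}$ for all $v\ne0$, then $Rk$ and $P^+Rk$ are continuous, and bounded in $C^\beta_u$ uniformly in $\om$. If a sequence $k_n$ satisfies this bound and tends to zero in $\mathcal D'(\R^3\setminus\{0\})$, then $Rk_n$ and $P^+Rk_n$ tend to zero uniformly.
\end{lemma}
\begin{proof}
We have $|k(v)-k(v')|\ls|v-v'|^\beta(E(v)+E(v'))$, where $E=r_v^{-5/4-\beta}\rho^{-5}$. Since $5/4+\beta<2$, the function $E$ is uniformly integrable over planes, and $RE\ls\ju^{-3}$. This proves the first claim. By the Arzel\`a-Ascoli theorem, $k_n\to0$ locally uniformly away from the origin. Hence $Rk_n\to0$ uniformly. By interpolation it also tends to zero in $C^{\beta/2}_u\cap L^1_u$, uniformly in $\om$.
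\end{proof}

Differentiating the equation gives
\begin{gather}
Q(f)=a:\nabla^2f+(\nabla\cdot a-b)\cdot\nabla f-(\nabla\cdot b)f,\label{nd}\\
\partial_jQ(f)=a:\nabla^2\partial_jf+S_j,\qquad S_j=\partial_ja:\nabla^2f+\partial_j\big[(\nabla\cdot a-b)\cdot\nabla f-(\nabla\cdot b)f\big].\label{nd2}
\end{gather}
The most singular term in $S_j$ is $\nabla^2a\,\nabla f$. Since $\nabla f(0)=0$, it is of size $r_v^{-5/4}$ by \eqref{ab}.

For a threshold state, Lemma \ref{coef} applies with $(W^s,Z^s)=\chi(W_*,Z_*)$, by Lemmas \ref{geom} and \ref{WZ}. So Lemma \ref{plane} shows that $\alpha[Q(f_*)]=P^+R(\om\cdot\nabla Q(f_*))$ is a continuous function. We define
\[
\mu(f_*)=\alpha[Q(f_*)](e_3,0).
\]
The inequality $\mu(f_*)>0$ says that at $f_*$ the collision operator points out of the stable set.

\subsection{Estimates up to the threshold}

We measure the distance to $f_*$ by
\[
d(t)=\|g-g_*\|_{H^2}+\|\rho^{-N}(g-g_*)\|_{H^3}+\|(\alpha,F)-(\alpha_*,F_*)\|_{C^2(\Sigma)},
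\]
where $N$ is an absolute constant that is chosen below.

\begin{theorem}\label{up}
Let $f_*$ be a threshold state. There are $\delta_0,T_0,C>0$ such that for every even stable $f_0\in\X$ with $\|g_0-g_*\|_{H^6}\le\delta_0$, and all $t<\min(T_0,T^*)$,
\begin{equation}\label{upb}
\|f\|_{C^{2,\beta}}\le C,\qquad\|\nabla^3f\|_v+\|\nabla\partial_tf\|_v\le Cr_v^{-5/4}\rho^Ce^{-\rho}.
\end{equation}
Moreover $d(t)\to0$ as $\delta_0,T_0\to0$, uniformly over such $f_0$ and $t$.
\end{theorem}

The constants do not depend on the stability margin of $f_0$.

\begin{proof}
We use a continuity argument. Assume that on $[0,T]$, with $T<\min(T_0,T^*)$,
\begin{equation}\label{boot}
d(t)\le\delta,\qquad\sup_\om\,[\nabla_{\om,u}^2(\alpha,F)]_{C^\beta_u([-2,2])}\le u_0^{-\beta}.
\end{equation}
The parameters are chosen in the order $N$, $u_0$, $\delta$, $(\delta_0,T_0)$. The implicit constants below depend only on $f_*$ and $N$.

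\emph{Step 1: The coefficients.} Let $\chi_0=\chi(u/u_0)$ with $u_0\le1$. We set
\[
W^s=\chi W_*+\chi_0(W-W_*),\qquad W^r=(1-\chi)W_*+(1-\chi_0)(W-W_*),
\]
and split $Z$ in the same way. On $|u|\le2u_0$, assumption \eqref{boot} bounds the scaled norms $|\nabla^j(\alpha,F)|_*$, $j\le2$, independently of $u_0$. The proof of Lemma \ref{geom} treats each dyadic interval in $u$ separately, so it gives \eqref{sing} in this region.

The fields $\Gamma$ act boundedly on $\chi_0$. The terms in which $\partial_u$ falls on $\chi_0$ are supported in $u_0\le|u|\le2u_0$. They contain at most one derivative of $W-W_*$ or $Z-Z_*$, so their Lipschitz norm is at most $C(u_0)\delta$. By Lemma \ref{WZ}, $(1-\chi_0)(W-W_*,Z-Z_*)$ tends to zero with $\delta$ in the norm \eqref{reg}.

Hence, for $\delta\le\delta(u_0)$, Lemma \ref{coef} holds with constants independent of $u_0$ and $\delta$. We also have $f\ls e^{-\rho}$, and $a\ge c\rho^{-3}$ as in Lemma \ref{WZ}.

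\emph{Step 2: Second derivatives.} Away from the origin, the coefficients in \eqref{nd} are bounded in $C^\beta$. Lemma \ref{schauder} and a covering give
\[
\|f\|_{C^{2,\beta}(B_v)}\ls\rho^{C_1}e^{-\rho}\qquad\text{for }|v|\ge1,
\]
with an absolute exponent $C_1$. Near the origin, \eqref{ab} and $\nabla f(0)=0$ show that
\[
\|(\nabla\cdot a)\cdot\nabla f\|_v\ls r_v^{1/4}\|f\|_{C^{1,1/2}(B_2)} .
\]
So the lower order terms in \eqref{nd} are bounded in $C^\beta(B_2)$ by $C\|f\|_{C^{1,1/2}(B_2)}$. We treat them as a source in Lemma \ref{schauder}, interpolate between $L^\infty$ and $C^{2,\beta}$, and use the bound already obtained for $|v|>1/2$. The remaining term is absorbed. This proves the first estimate in \eqref{upb}.

\emph{Step 3: Third derivatives.} The function $k=\partial_jf$ solves $\partial_tk-a:\nabla^2k=S_j$. By Step 2 and \eqref{ab},
\[
|k|\ls r_v\,\rho^{C_1}e^{-\rho},\qquad\|S_j\|_v\ls r_v^{-5/4}\rho^{N+1+C_1}e^{-\rho}.
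\]
We apply Lemma \ref{schauder}, rescaled to balls of radius comparable to $r_v$, and use \eqref{nd2}. We obtain
\begin{equation}\label{third}
\|\nabla^3f\|_v+\|\nabla\partial_tf\|_v\ls r_v^{-5/4}\rho^{N+C_2}e^{-\rho},
\end{equation}
where the exponent $C_2\ge C_1$ does not depend on $N$. We now fix $N$ such that
\[
\frac{3(N+C_2)}{3+\beta}\le N-2 .
\]
The second derivatives of $(\alpha,F)$ are obtained by applying $P^+R$ or $R$ to derivatives of $f$ of order at most three, with polynomial coefficients. By Lemma \ref{plane}, their $C^\beta_u$ norm is at most some $M_0$ that is independent of $u_0$. We enlarge $M_0$ so that it also bounds this norm for all admissible initial data, and we choose $u_0$ with $u_0^{-\beta}\ge2M_0$. This improves the second bound in \eqref{boot}.

\emph{Step 4: Smallness of $d$.} Let $\delta_0,T_0\to0$. Since $\partial_tf$ is bounded, $f\to f_*$ uniformly. By Steps 2 and 3, $g\to g_*$ in $C^2_{loc}(\R^3)$ and in $C^3_{loc}(\R^3\setminus\{0\})$. Lemma \ref{plane} shows that the last term in $d$ tends to zero.

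Interpolating \eqref{third} with the bound on $\|g\|_\infty$ gives $|\nabla^jg|\ls r_v^{-5/4}\rho^{N-2}$ for $j\le3$. So the second term in $d$ tends to zero by dominated convergence.

For the first term we use \eqref{en} with $|\gamma|\le2$. We take $\psi=0$ on $B_{R_0}$ and $\psi=1$ outside $B_{2R_0}$, where $R_0\ge1$. The right-hand side is bounded, by \eqref{boot}, the last assertion of Lemma \ref{coef} and Sobolev's inequality. Hence
\[
\|g(t)\|^2_{H^2(|v|>2R_0)}\le\|g_0\|^2_{H^2(|v|>R_0)}+CT_0 .
\]
Together with the local convergence, this shows that $g\to g_*$ in $H^2$.

Thus $d\le\delta/2$ for small $\delta_0$ and $T_0$. Both bounds in \eqref{boot} hold strictly at $t=0$ and have been improved. So they hold for all $t<\min(T_0,T^*)$.
\end{proof}

\subsection{A threshold state with a cold core}

Let $G_\sigma$ be the centered Gaussian probability density with covariance $\operatorname{diag}(1,1,\sigma^2)$, where $\sigma<1$. Its Radon transform is a Gaussian with variance $\sigma_\om^2=\sigma^2\om_3^2+1-\om_3^2$. Hence $\alpha[G_\sigma](\om,0)=-\sigma_\om^{-2}$.

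\begin{lemma}\label{core}
Let $s,j,\nu$ be as in Theorem \ref{T2}. For some $\kappa>0$ there is a threshold state $f_*$ of mass one with
\[
\|\rho^j(f_*-M)\|_{H^s}<\nu,\qquad\mu(f_*)>0,\qquad\partial_3^2f_*(0)<0 .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: The groove.} With $m_0=\int e^{-\rho}$ and small $\kappa,\sigma$, let
\[
f^\lambda=(1-\kappa m_0)M+\kappa e^{-\rho}+\lambda(M-G_\sigma).
\]
Then $\alpha[f^\lambda](\om,0)=-\gamma_\kappa+\lambda(\sigma_\om^{-2}-1)$ with a constant $\gamma_\kappa=1+O(\kappa)$. This function of $\om$ has nondegenerate maxima exactly at $\pm e_3$. The maximum equals $s_0$ for
\[
\lambda=\lambda_0:=\frac{s_0+\gamma_\kappa}{\sigma^{-2}-1}\simeq\sigma^2 .
\]
Put $\bar f=f^{\lambda_0}$. Since $G_\sigma\le M/\sigma$, we have $\bar f\in\X$. Also $\bar F''(e_3,0)\simeq1/\sigma$ and $\|\rho^j(\bar f-M)\|_{H^s}\ls\kappa+\sigma^{3/2-s}$. We fix $\kappa$ and $\sigma$ so that this norm is less than $\nu$.

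For a radial function $k$ one has $(Rk)'=-2\pi uk(|u|)$. Therefore, for $u>0$,
\[
\frac{\bar F'(\om,u)}u\,e^{u^2/2\sigma_\om^2}=\frac{\lambda_0}{\sqrt{2\pi}\,\sigma_\om^3}-2\pi\big[(1-\kappa m_0+\lambda_0)M(u)+\kappa e^{-\ju}\big]e^{u^2/2\sigma_\om^2}.
\]
The right-hand side is strictly decreasing in $u$, because $\sigma_\om\le1$. So a zero $u\ne0$ of $\bar F'(\om,\cdot)$ is a global maximum of $\bar F(\om,\cdot)$. At such a point
\[
\bar\alpha(\om,u)=\int\frac{\bar F(\om,\tilde u)-\bar F(\om,u)}{(\tilde u-u)^2}\,d\tilde u<0 .
\]
This shows that $\bar f$ is a threshold state.

\emph{Step 2: The core.} Fix $L>0$. For large $K$, let
\[
h_K(v)=\frac LKM(Kv),\qquad f_K=f^{\lambda_K}-\frac L{K^4}M+h_K,\qquad\lambda_K=\lambda_0+L\,\frac{K^{-2}-K^{-4}}{\sigma^{-2}-1}.
\]
Then $f_K$ has mass one. Since $\alpha[h_K](\om,u)=LK^{-2}\alpha[M](Ku)$, the maximum of $\alpha_K(\cdot,0)$ is again $s_0$. It is attained at $\pm e_3$ and is nondegenerate. As $K\to\infty$, we have $g_K\to\bar g$ in $H^2$ and $\alpha_K\to\bar\alpha$ in $C^1(\Sigma)$. Hence $f_K$ is a threshold state for large $K$.

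The norms $|\nabla^i(\alpha_K,F_K)|_*$, $i\le2$, are bounded uniformly in $K$. On $|u|\ge1$, the contributions of $h_K$ to $\alpha$, $F$ and $y$ tend to zero with all derivatives. So Lemmas \ref{geom} and \ref{coef} apply to $f_K$, with reference state $\bar f$ and with constants independent of $K$. The coefficients $a_K,b_K$ converge pointwise to $\bar a,\bar b$, since by \eqref{sing} their integrands are uniformly integrable over $S^2$.

\emph{Step 3: The sign of $\mu$.} Write $\ell(k)=\alpha[k](e_3,0)$ and $\mathcal L_Kk=\nabla\cdot(a_K\nabla k-b_Kk)$. Then
\[
\mu(f_K)=\ell\big(\mathcal L_K(f_K-h_K)\big)+\ell(\mathcal L_Kh_K).
\]
The even functions $f_K-h_K$ converge to $\bar f$ in the Schwartz space. By \eqref{ab}, \eqref{nd2} and Lemma \ref{plane}, the first term tends to $\mu(\bar f)$. This number does not depend on $L$.

For the second term we use $\nabla h_K=-K^2vh_K$ and $\ell(k(K\,\cdot))=K^{-1}\ell(k)$. We find
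\[
\ell(\mathcal L_Kh_K)=-L\,\ell\big(\nabla\cdot(A_KM)\big),\qquad A_K(v)=a_K(v/K)\,v+K^{-1}b_K(v/K).
\]
The estimates for $av$ and $b$ in Lemma \ref{coef} give $|\nabla A_K|\ls1$ and $\|\nabla^2A_K\|_v\ls r_v^{-1/4}\rho^{N+1}$. Also $A_K(v)\to\bar a(0)v$ pointwise. By Lemma \ref{plane}, the second term tends to
\[
L\,\ell\big(\bar a(0):\nabla^2M\big)=L\,\bar a_{33}(0)\,\alpha[M]''(0)=2L\,\bar a_{33}(0).
\]
Since $\bar a_{33}(0)>0$, we can choose $L$ such that $\mu(\bar f)+2L\bar a_{33}(0)>0$. Finally $\partial_3^2f_K(0)\to-\infty$. So $f_*=f_K$ has all the required properties for large $K$.
\end{proof}

\subsection{Formation of the singularity}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $f_*$ be given by Lemma \ref{core}, and consider the solutions in Theorem \ref{up}. As $\delta_0,T_0\to0$, their coefficients converge pointwise and boundedly to $a_*,b_*$. Hence $Q(f(t))\to Q(f_*)$ in the sense of distributions. By \eqref{upb} and Lemma \ref{plane}, $\partial_t\alpha=\alpha[Q(f)]$ converges uniformly to the continuous function $\alpha[Q(f_*)]$. The maximum points $\pm\om_0(t)$ converge to $\pm e_3$. We can therefore fix $\delta_0$ and $T_0$ such that $\eta$ is Lipschitz and
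\begin{equation}\label{eta}
-C\le\frac{d\eta}{dt}\le-\frac{\mu(f_*)}2\qquad\text{for a.e. }t<\min(T_0,T^*).
\end{equation}

Take $f_0=f_*-\lambda(M-G_\sigma)$ with $\lambda>0$ small. Then $0<\eta(0)<\mu(f_*)T_0/2$. The function $f_0$ is stable, by \eqref{dist} on $\Sigma$ and by its closeness to $f_*$ elsewhere. These properties persist under small even perturbations of $g_0$ in $H^6$.

Since $\eta>0$ as long as the solution exists, \eqref{eta} implies $T^*<T_0$. If $\eta(t)$ had a positive limit as $t\to T^*$, the solution would be uniformly stable by \eqref{dist}, and bounded in $H^2$. This contradicts Lemma \ref{cont}. Hence $\eta(t)\to0$, and \eqref{rate} follows from \eqref{eta}.

It remains to prove that the integral in \eqref{blow} diverges. Let $\tilde w=w\circ\alpha$ and $\partial_\om=\om\cdot\nabla_v$. Equation \eqref{eq} can be written as
\[
\partial_tf=\int_{S^2}\partial_\om\big[\tilde w(\om,\om\cdot v)\,J(\om,v)\big]\,d\om,\qquad J=F(\om,\om\cdot v)\,\partial_\om f-F'(\om,\om\cdot v)\,f .
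\]
The function $J$ is odd in $v$, so $J$ and $\nabla^2J$ vanish at $v=0$. Therefore
\begin{equation}\label{lap}
\partial_t\Delta f(t,0)=\int_{S^2}\big[3\,\tilde w''\,\partial_\om J+\tilde w\,\Delta\partial_\om J\big](\om,0)\,d\om .
\end{equation}
By \eqref{wj} and \eqref{upb}, the second term contributes at most $C(1+\|\rho^3\nabla^4f\|_\infty)$ in absolute value.

In the first term, $\partial_\om J(\om,0)=F\,\partial_\om^2f(0)-F''f(0)$ is bounded. For $f=f_*$ and $\om=\pm e_3$ it is negative. If $\delta_0$ and $T_0$ were chosen small, it is thus at most $-c$ for $\om$ in a fixed neighborhood of $\pm e_3$. In this neighborhood we use $\alpha'(\om,0)=i\pi F''$, \eqref{sr} and \eqref{wj} to get
\[
\tilde w''(\om,0)=-2(\pi F'')^2\int_0^\infty\frac{r^3\,dr}{(s(r)-\alpha(\om,0))^4}+O\Big(\frac1{\eta+\theta^2}\Big)\le-\frac c{(\eta+\theta^2)^2}+\frac C{\eta+\theta^2}.
\]
Elsewhere $\tilde w''(\om,0)$ is bounded. Inserting these estimates into \eqref{lap} gives
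\[
\partial_t\Delta f(t,0)\ge\frac c{\eta(t)}-C|\log\eta(t)|-C\big(1+\|\rho^3\nabla^4f(t)\|_\infty\big).
\]
The function $\Delta f(t,0)$ is bounded. By \eqref{rate}, $|\log\eta|$ is integrable on $[0,T^*)$ and $1/\eta$ is not. This proves \eqref{blow}.
\end{proof}

\section{Global solutions for isotropic Coulomb plasmas}\label{S:rad}

In this section $\phi$ is the Coulomb potential, and $f=f(t,r)$ with $r=|v|$ has mass one. Then
\begin{equation}\label{radF}
F(u)=2\pi\int_{|u|}^\infty rf\,dr,\qquad\alpha(0)=-4\pi\int_0^\infty f\,dr,\qquad\alpha(u)=\alpha(0)-2\pi u\,P^+[f(|\cdot|)](u).
\end{equation}
Since $F'(u)\ne0$ for $u\neq0$ and $\alpha(0)<0$, every radial element of $\X$ is stable. The equation becomes
\begin{equation}\label{radeq}
\begin{gathered}
\partial_tf=\nabla\cdot(\fa\nabla f-bf),\qquad\fa=\frac A{r^3},\qquad b=-\frac{Bv}{r^3},\qquad\nabla\cdot b=-\frac{4\pi|Z(r)|}r,\\
A(r)=4\pi\int_0^ru^2W\,du,\qquad B(r)=4\pi\int_0^ru|Z|\,du .
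\end{gathered}
\end{equation}
The number $|Z|$ is the Poisson integral of the function $\frac s2\mathbf 1_{[0,s_1]}(s)$, evaluated at $\Re\alpha+i|\Im\alpha|$. This function is at most $C\min(1,|s|^{3/4})$. Together with the definition of $w$, this gives bounds that hold for every $f$:
\begin{equation}\label{univ}
|Z|\ls\min(1,|\alpha|^{3/4}),\qquad w(\alpha)F'^2\ls1,\qquad w(\alpha)\gtrsim(1+|\alpha|)^{-2}.
\end{equation}
In particular $|b|\ls1$.

We assume that $T^*<\infty$ and derive a contradiction. From now on the constants depend on $f_0$ and $T^*$, but not on $t<T^*$.

\subsection{Absence of concentration}

By the symmetry of \eqref{BL} in $v$ and $v'$, mass and energy are conserved and $\int f\log f$ decreases. Hence there are $r_0\in(0,1)$ and $R_0$ such that the shell $r_0<|v|<R_0$ always carries mass at least $1/2$. Consequently, for some $c,\lambda>0$,
\begin{equation}\label{bulk}
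F\ge c\ \text{ on }[0,r_0],\qquad\alpha(0)\le-c,\qquad\sup_{r\ge r_0}f>\lambda .
\end{equation}

\begin{lemma}\label{L4}
We have $\|f\|_{L^4}+F(0)+|\alpha(0)|\ls1$. Moreover, there is $r_1>0$ such that $\fa\simeq1$ for $r\le r_1$.
\end{lemma}
\begin{proof}
We first show that $|b|^2/\fa=B^2/(rA)$ is bounded. For $r\le r_0$, the Cauchy-Schwarz inequality, \eqref{univ} and \eqref{bulk} give
\[
B^2\ls A\int_0^r\frac{w(\alpha)F'^2}F\,du\ls Ar .
\]
Now let $r\ge r_0$. The functions $uF'$ and $u^3F'$ are bounded in $L^1$ by the mass and the energy. By \eqref{mom} and the weak type estimate, $|\alpha|\le C$ on half of $[r_0/2,r_0]$. Hence $A(r)\ge A(r_0)\ge c$. The weak type estimate also gives $\int_U^{2U}|P^+[u^3F']|^{3/4}du\ls U^{1/4}$. By \eqref{mom} it follows that
\[
\int_U^{2U}u|\alpha|^{3/4}\,du\ls U^{1/2}\qquad\text{for }U\ge r_0 .
\]
So $B^2\ls r$ by \eqref{univ}, and the claim follows.

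Testing \eqref{radeq} with $f^3$ now gives
\[
\frac d{dt}\int f^4\le3\int\frac{|b|^2}{\fa}f^4\ls\int f^4 .
\]
The bounds on $F(0)$ and $\alpha(0)$ follow from H\"older's inequality.

By \eqref{radF} and the boundedness of $P^+$ on $L^4(u^2du)$, we have $\int|\alpha-\alpha(0)|^4u^{-2}du\ls1$. So the set of $u\in[0,r]$ with $|\alpha(u)-\alpha(0)|>|\alpha(0)|/2$ has measure at most $Cr^2$. For $r\le r_0$ we have $W\simeq1$ outside this set. This gives $\fa\gtrsim1$ for small $r$. On the exceptional set we use $W\ls1/u$, which is proved in Lemma \ref{ratio} below using only the bound on $F(0)$. This set then contributes at most $Cr^3$ to $A(r)$.
\end{proof}

\subsection{Quantitative stability}

Since $W=|Z|F/(2\pi uf)$ for $u>0$, the diffusion can only become large where $f$ is small compared with its tail. We rule this out by two comparison arguments in doubled variables, in the spirit of Kruzhkov \cite{Kru}. The second uses the equation for the mass function, which Gualdani and Guillen \cite{GG} employed for the Landau equation.

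\begin{lemma}\label{ratio}
We have $F(u)\ls\ju f(u)$ for $u\ge0$. In particular $W\ls1+1/u$.
\end{lemma}
\begin{proof}
On compact subintervals of $[0,T^*)$, the function $e^\rho f$ tends to $\kappa$ uniformly as $r\to\infty$. This guarantees that the extrema used below are attained.

\emph{Step 1: $f$ is almost decreasing.} We claim that
\begin{equation}\label{mono}
\min(f(t,r'),\lambda)\le C_3f(t,r)\qquad\text{for }0\le r\le r' .
\end{equation}
Let $E=\log\min(f(r'),\lambda)-\log f(r)$, which is bounded above at $t=0$. Consider a positive maximum of $E(t)$ over $0\le r\le r'$. Then $r<r'$, and $r$ is a local minimum of $f$. Since $\nabla\cdot b\le0$, we get $\partial_tf(r)\ge0$.

If $f$ exceeds $\lambda$ somewhere on $[r,\infty)$, we may take $r'$ to be such a point, and then $\partial_tE\le0$. Otherwise $r>r_0$ by \eqref{bulk}, and $r'$ is a local maximum of $f$. In this case $\partial_t\log f(r')\le4\pi|Z|/r_0\ls1$. So $\sup E$ grows at most linearly in time, which proves \eqref{mono}.

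\emph{Step 2: Decay of the tail mass.} Let $\mathcal M(r)=\int_{|v|>r}f$ and $\xi=-\log\mathcal M$. Integrating \eqref{radeq} gives
\[
\partial_t\xi=\fa\Big(\partial_r^2\xi-(\partial_r\xi)^2-\frac2r\partial_r\xi\Big)+|b|\,\partial_r\xi .
\]
The quantity $\Theta(t)=\sup_uF/(\ju f)$ is locally bounded on $[0,T^*)$. By \eqref{univ}, we have $\fa\ls\Theta$ for $r\ge1$. Fix $T<T^*$ and set
\[
l=2+\Big(\int_0^T\Theta\,dt\Big)^{1/2},\qquad\tilde E=\xi(r')-\xi(r)-\frac{r'-r}l\quad\text{for }0\le r\le r' .
\]
At $t=0$ we have $\tilde E\ge-C$, uniformly in $l\ge2$.

Consider a minimum of $\tilde E(t)$ with value below $-1$. Since $\xi$ is increasing, $r'-r\ge l$. At $r'$ we have $\partial_r\xi=1/l$ and $\partial_r^2\xi\ge0$. Hence $\partial_t\xi(r')\ge-C\Theta/l^2$. If $r>0$, then $\partial_r\xi=1/l$ and $\partial^2_r\xi\le0$ at $r$, so $\partial_t\xi(r)\le C$. If $r=0$, then $\partial_t\xi(r)=0$. It follows that on $[0,T]$
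\[
\tilde E\ge-C-Cl^{-2}\int_0^T\Theta\,dt-CT^*\ge-C_4 .
\]
In particular $\mathcal M(r+l')\le\mathcal M(r)/2$, where $l'=(C_4+1)l$.

\emph{Step 3: Conclusion.} By Step 2, the mass beyond $r+l'$ is at most the mass between $r$ and $r+l'$. Therefore
\[
F(r)\le4\pi\int_r^{r+l'}r'f(r')\,dr' .
\]
If $C_3f(r)<\lambda$, then \eqref{mono} gives $f(r')\le C_3f(r)$ for all $r'\ge r$. So $F(r)\ls l^2\langle r\rangle f(r)$. Otherwise $F(r)\le F(0)\ls f(r)$. Altogether
\[
\Theta(T)\ls l^2\ls1+\int_0^T\Theta\,dt,
\]
and Gronwall's lemma bounds $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We verify the hypotheses of Lemma \ref{cont}. By Lemmas \ref{L4} and \ref{ratio}, and since $A$ is increasing, we have $c\rho^{-3}\le\fa\le C$. The drift $b$ is bounded. By the De Giorgi-Nash-Moser theorem \cite[Chapter III]{LSU} and the $L^4$ bound, $f$ is bounded in $C^\gamma(B_4)$ for some $\gamma\in(0,1)$. By \eqref{mono} and \eqref{bulk}, $f\ge c$ on $B_{r_0}$.

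For $r\ge r_0$, the function $W$ is bounded. So \eqref{radeq} shows that $\fa$ and $b$ are uniformly Lipschitz there, and the coefficient $\fd$ in \eqref{geq} is bounded. The maximum principle for $\kappa+g$ on $\{r\ge r_0\}$ gives $c\le\kappa+g\le C$. This is condition (i) of Definition \ref{unif}.

Next let $|v|\ge2$. On the ball of radius $c\rho^{-3}$ around $v$, the function $\fa(t,\cdot)$ is comparable to $\fa(t,v)$. We rescale this ball to unit size and change the time variable so that the diffusion coefficient at the center equals one. The resulting equation is uniformly parabolic with bounded drift. The same theorem gives
\[
\|f\|_{C^\gamma(B(v,1))}\ls\rho^Ce^{-\rho}.
\]
Therefore $\alpha$ and $P^+[u^3F']$ are bounded in $C^\gamma(\R)$. By \eqref{mom} we have $y_1=1+O(1/u)$, and $y_2=2\pi e^uf(u)\simeq1$. This is condition (iii). Condition (ii) holds near $u=0$ because $\alpha(0)\le-c$ and $\alpha$ is equicontinuous. It holds elsewhere because $|\Im\alpha|=2\pi^2|u|f$. So the solution is uniformly stable.

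It remains to bound $\Pi$. By Lemma \ref{WZ}, $|W|+|Z|\ls\ju^{-2}$. We have
\[
a(v)=\frac1r\int_{-r}^r\mathcal P\Big(\frac ur,\frac vr\Big)W(u)\,du
\]
with a matrix-valued polynomial $\mathcal P$, and there is a similar formula for $b$. Hence $|\nabla a|+|\nabla b|\ls r^{-2}$ for $r\ge1$.

On $B_4$, the coefficients $a$ and $b$ are bounded in $C^\gamma$, uniformly in time. The Schauder estimate for equations in divergence form \cite{Lie,DZ} then bounds $f$ in $C^{1,\gamma}(B_3)$. So $\alpha,W,Z$ are bounded in $C^1([-2,2])$, and $a,b$ are bounded in $C^1(B_2)$.

Thus $\Pi$ is bounded on $[0,T^*)$. By Lemma \ref{cont} the solution extends beyond $T^*$, which is a contradiction.
\end{proof}

\end{document}
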